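# Resolutions of singularities adapted to the minimal exponent, with applications to exponential sums and congruences modulo $p^m$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

In this paper we prove that a hypersurface whose minimal exponent is at least 2 has a resolution of singularities whose numerical data exhibit this bound. We then use such resolutions to estimate oscillatory integrals over $p$-adic fields. For every polynomial phase and every prime, the decay exponent is at least the smaller of 2 and the minimal exponent. This gives new estimates for exponential sums and congruences modulo $p^m$, with no nondegeneracy or homogeneity hypothesis.

Greenblatt [G] bounded such integrals in terms of Newton polyhedra, by way of the measures of sublevel sets. If the phase has a nonsingular zero in the domain, no argument through sublevel sets can give an exponent larger than 1. Larger exponents reflect cancellation. They are understood for special phases, such as nondegenerate polynomials [DS][CaN] and weighted homogeneous polynomials with an isolated singularity [I][NY]. For a general phase the expected exponent is Saito's minimal exponent [CMN][CN]. Over $\mathbf R$ and $\mathbf C$ one can reach it by integrating by parts with the Bernstein–Sato equation, a tool with no $p$-adic counterpart.

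Let $K$ be a finite extension of $\mathbf Q_p$, let $\psi$ be a nontrivial additive character of $K$, and let $\Phi$ be a locally constant, compactly supported function on $K^n$. For a nonconstant $f\in K[x_1,\dots,x_n]$ we consider
$$I(\lambda)=\int_{K^n}\psi(\lambda f(x))\,\Phi(x)\,dx \tag{1.1}$$
and Igusa's zeta functions
$$\mathcal Z(s,\chi)=\int_{K^n}\chi(\operatorname{ac} f(x))\,|f(x)|^s\,\Phi(x)\,dx. \tag{1.2}$$
Here $\chi$ is a character of the unit group and $\operatorname{ac}$ is the angular component. We fix an embedding of $K$ in $\mathbf C$. The results do not depend on this choice.

**Definition 1.1.** Let $b(s)$ be the local Bernstein–Sato polynomial of $f-f(x)$ at $x\in\mathbf C^n$. The *minimal exponent* $\tilde\alpha_x(f)$ is the smallest root of $b(-s)/(s-1)$. It is $\infty$ if $x$ is not a critical point.

At a critical point, $\tilde\alpha_x(f)$ is a positive rational number, at most $n/2$. It is lower semicontinuous along each level set of $f$, and $\min(\tilde\alpha_x(f),1)$ is the log canonical threshold. It exceeds 1 exactly when the level set through $x$ has a rational singularity there. For these facts see [S1], [S2] and [MP2].

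**Definition 1.2.** Let $f$ be a function on a smooth variety $X$, with zero scheme $Z$. A *log resolution* is a proper morphism $\pi:Y\to X$ from a smooth variety that is an isomorphism over $X\setminus Z$, and for which $\pi^*Z=\sum N_iD_i$ has simple normal crossings. We write $K_{Y/X}=\sum(\nu_i-1)D_i$.

Our first result is geometric.

**Theorem 1.1.** *Let $k$ be a subfield of $\mathbf C$, let $X$ be a principal open subset of $\mathbf A^n_k$, and let $f$ be a nonconstant regular function on $X$ with zero scheme $Z$. Suppose that $\tilde\alpha_x(f)\ge 2$ for all $x\in Z(\mathbf C)$. Then there is a log resolution, defined over $k$, in which the strict transform of $Z$ is smooth and every exceptional divisor satisfies*
$$\nu_i\ge 2N_i. \tag{1.3}$$

For reduced $Z$ the converse is due to Mustață and Popa [MP2, Corollary D]. Together the two results characterize hypersurfaces of minimal exponent at least 2, the 1-Du Bois hypersurfaces, by their numerical data. An arbitrary resolution will not do. Repeatedly blowing up the intersection of the strict transform with an exceptional divisor produces ratios $\nu_i/N_i$ as close to 1 as one likes. The lack of a way to construct resolutions with large ratios is noted in [N].

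**Theorem 1.2.** *Let $\alpha$ be the minimum of $2$ and the numbers $\tilde\alpha_x(f)$ for $x$ in the support of $\Phi$.*

**a)** *There is a constant $C$ such that for $|\lambda|\ge 2$,*
$$|I(\lambda)|\le C\,|\lambda|^{-\alpha}(\log|\lambda|)^{n-1}. \tag{1.4}$$

**b)** *Every pole of every $\mathcal Z(s,\chi)$ has real part equal to $-1$ or at most $-\alpha$.*

Part b) is what the strong monodromy conjecture predicts in the half-plane $\operatorname{Re}s>-\alpha$, here for all primes and all test functions. Since minimal exponents at critical points are at most $n/2$, the cap at 2 loses nothing when $n\le 4$. Thus every polynomial in at most four variables has the decay predicted by its minimal exponent.

For $\alpha\le1$ the theorem is classical, and Cluckers, Mustață and Nguyen [CMN] made it uniform in $p$. They also raised the question of comparing the $p$-adic decay exponent with the minimal exponent. Beyond 1, the best general estimate we know is Nguyen's [N, Theorem B], which extends work of Cluckers, Kollár and Mustață. It allows any exponent below the log canonical threshold of $(f)+J_f^2$, where $J_f$ is the Jacobian ideal. This is usually smaller than the minimal exponent. For a nonsingular form of degree $d$ with $n>d\ge3$, it is $(n+d-2)/(2d-2)$ rather than $n/d$.

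We do not obtain the full conjecture. If the minimal exponent exceeds 2, we prove only the exponent 2. We prove no lower bounds, and our constants depend on $p$. The restriction to 2 arises because we use only the first Hodge ideal, which supplies vector fields. The higher Hodge ideals supply operators of higher order, which our argument cannot use.

The proof of Theorem 1.1 starts from a resolution of $Z$ itself and builds the ambient variety around it. This is a deformation problem for a filtered algebra, and the first Hodge ideal removes its obstructions. The link between the 1-Du Bois condition and first-order deformations appears for isolated singularities in work of Friedman and Laza [FL]. The use of graded deformations of negative weight goes back to Pinkham [P].

**Number theoretic consequences.**

In Theorems 1.3 and 1.4, $f\in\mathbf Z[x_1,\dots,x_n]$ is nonconstant, $p$ is any prime, and $\alpha(f)$ is the minimum of 2 and all the $\tilde\alpha_x(f)$ with $x\in\mathbf C^n$. The constants depend only on $f$ and $p$.

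**Theorem 1.3.** *Suppose $\alpha(f)>1$. For each integer $c$ there is a number $\delta_p(c)$ such that for all $m\ge1$,*
$$\Big|\,p^{-m(n-1)}\,\#\{x \bmod p^m: f(x)\equiv c \bmod p^m\}-\delta_p(c)\Big|\le C\,m^{n-1}p^{-m(\alpha(f)-1)}.$$

**Theorem 1.4. a)** *For all $m\ge1$ and all integers $a$ prime to $p$,*
$$p^{-mn}\,\Big|\sum_{x \bmod p^m}e^{2\pi i af(x)/p^m}\Big|\le C\,m^{n-1}p^{-m\alpha(f)}.$$

**b)** *Suppose $f$ has degree $d\ge2$, and the critical locus of its leading form has dimension $s$. Then a) holds with $\min\big((n-s)/d,\,2\big)$ in place of $\alpha(f)$.*

Part b) gives, at each prime, the exponent conjectured by Cluckers and Nguyen [CN] whenever $n-s\le 2d$. The sums for $x_1^d+\dots+x_n^d$, with $p\nmid d$ and $d\mid m$, show that this exponent cannot be improved.

## 2. Lifting lemmas

Throughout this section $X=\operatorname{Spec}R$, $f$ and $Z$ are as in Theorem 1.1, and $Z$ is irreducible and singular. By [S1], $Z$ is normal with rational, hence canonical, singularities. Put $\bar R=R/fR$ and $\omega=dx_1\wedge\dots\wedge dx_n$, and let $\omega_Z$ be the residue of $\omega/f$ along $Z$.

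We adjoin two variables and write
$$L=k(X)(T,t),\qquad \Omega=\omega\wedge\frac{dT}{T}\wedge\frac{dt}{t}.$$
For a divisorial valuation $V=c\operatorname{ord}_\Gamma$, with $c>0$, and a rational top form $\Xi$, put $V(\Xi)=c(\operatorname{ord}_\Gamma\Xi+1)$. Then $V(g\Xi)=V(g)+V(\Xi)$. Suppose that near the center of $V$ on a smooth model, $\Xi$ has at worst logarithmic poles along a simple normal crossing divisor. Then $V(\Xi)\ge0$. Equality holds if $\Xi$ generates the logarithmic top forms and $V$ is monomial for that divisor.

Our first lemma constructs an approximate derivation transverse to $Z$.

**Lemma 2.1.** *There is a map $R\to R$, written $a\mapsto a'$, with $f'\equiv1 \bmod f$ and the following property. For all $a,b\in R$ and every divisorial valuation $V$ of $L$ that is nonnegative on $R$,*
$$V\big((a+b)'-a'-b'\big)\ge\min(V(a),V(b))+V(f)-V(\Omega), \tag{2.1a}$$
$$V\big((ab)'-a'b-ab'\big)\ge V(a)+V(b)+V(f)-V(\Omega). \tag{2.1b}$$

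**Proof.** Let $\pi_0:Y_0\to X$ be any log resolution, and let $F$ be the reduced preimage of $Z$. Let $\mathcal D_1$ be the sheaf of differential operators of order at most 1 on $X$. Consider the complex, in degrees $-1$ and $0$,
$$\Omega^{n-1}_{Y_0}(\log F)\longrightarrow\omega_{Y_0}(F)\otimes\pi_0^*\mathcal D_1,\qquad \eta\mapsto d\eta\otimes1+\sum_l(dx_l\wedge\eta)\otimes\partial_l .$$
The right action of operators on top forms, $g\omega\otimes\partial_l\mapsto-(\partial_lg)\omega$, maps its hypercohomology $\mathbf H^0$ to the forms on $X\setminus Z$. By the definition of the first Hodge ideal $I_1(Z)$ [MP1, §9], the image is $I_1(Z)\,\omega/f^2$. By Saito's theorem ([S3], or [MP2, Corollary C]), $I_1(Z)$ is the unit ideal exactly when the minimal exponent is at least 2 along $Z$. These statements are made over $\mathbf C$, but the map is $k$-linear and commutes with extension of scalars. So $\omega/f^2$ lies in the image over $k$.

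Represent a preimage by a Čech cocycle on a finite affine cover $\{U_i\}$ of $Y_0$. It consists of logarithmic $(n-1)$-forms $\eta_{ij}$ on $U_i\cap U_j$ and sections $(\omega/f)\otimes(c_i+\zeta_i)$ on $U_i$. Here $c_i$ is a rational function and $\zeta_i$ is a rational vector field. The condition on the image and the cocycle condition give
$$\zeta_if=1+f(\operatorname{div}\zeta_i-c_i),\qquad (\zeta_ia-\zeta_ja)\,\frac{\omega}{f}=da\wedge\eta_{ij}\quad(a\in R). \tag{2.2}$$

Put $0'=0$, and fix $a\neq0$. Choose $Y_a\to Y_0$ so that $Y_a\to X$ is a log resolution of $af$, and let $F_a$ be the support of the divisor of $af$ on $Y_a$. The forms $(da/a)\wedge\eta_{ij}$ make up a cocycle with values in $\omega_{Y_a}(F_a)$. Since $F_a=\lceil\epsilon\operatorname{div}(af)\rceil$ for small $\epsilon>0$ and $X$ is affine, relative Kawamata–Viehweg vanishing gives $H^1(Y_a,\omega_{Y_a}(F_a))=0$. So the cocycle equals $\tau_i-\tau_j$, for sections $\tau_i$ of $\omega_{Y_a}(F_a)$ over the preimages of the $U_i$. By (2.2), the rational function
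$$a'=\zeta_ia-af\,\tau_i/\omega \tag{2.3}$$
is independent of $i$.

At the generic point of a prime divisor of $X$, both resolutions are isomorphisms. If this point lies in $U_i$, then $c_i$, $\zeta_i$ and $af\tau_i/\omega$ are regular there. Hence $a'\in R$. For $a=f$, the last term of (2.3) vanishes along $Z$, so (2.2) gives $f'\equiv1 \bmod f$.

Given $V$, choose $i$ so that $U_i$ contains the center of $V$ on $Y_0$. The form $\tau_i\wedge dT/T\wedge dt/t$ has logarithmic poles on $Y_a\times\mathbf P^1\times\mathbf P^1$ near the center of $V$. Hence (2.3) gives
$$V(a'-\zeta_ia)\ge V(a)+V(f)-V(\Omega).$$
The same $i$ serves for every $a$, and $\zeta_i$ is a derivation. Both inequalities follow. ∎

We next choose a resolution $\tilde Z\to Z$ by blowing up centers over the singular locus, so that its exceptional locus $E=E_1+\dots+E_h$ has simple normal crossings. On $\tilde Z$ write
$$A=\operatorname{div}(\omega_Z)+E=\sum A_iE_i .$$
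The $A_i$ are positive integers. By blowing up the intersections of the $E_i$ in order of increasing dimension, we can arrange that
$$A_i\ne A_j\quad\text{whenever } i\ne j \text{ and } E_i\cap E_j\ne\emptyset. \tag{2.4}$$
Indeed, a divisor lying over $\bigcap_{i\in I}E_i$ gets the coefficient $\sum_{i\in I}A_i$, and two of the resulting divisors meet only if their index sets are strictly nested. Since $\tilde Z$ is obtained by such blowups, there is an effective divisor $H=\sum H_iE_i$ with $-H$ ample.

**Lemma 2.2.** *For every positive integer $N$, the algebra*
$$\bigoplus_{m,j\ge0}H^0\big(\tilde Z,\lfloor jA/N\rfloor-mH\big)$$
*is finitely generated over $\bar R$.*

**Proof.** We may extend scalars to $\mathbf C$ and treat each component separately. Choose a rational $\epsilon>0$ with $A-\epsilon H\ge0$. In the cone $m\le\epsilon j/N$ the divisors are effective and exceptional, so every summand is $\bar R$. This part is a finitely generated semigroup algebra.

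The cone $m\ge\epsilon j/N$ is spanned by $A-\epsilon H$ and $-H$. We use the following result [BCHM, Corollary 1.1.9]. On a smooth variety projective over an affine variety, the multigraded section ring of finitely many divisors $K+\Theta+B_i$ is finitely generated, provided that $\Theta\ge0$ is an ample $\mathbf Q$-divisor, $B_i\ge0$, and each $\Theta+B_i$ is a dlt boundary.

Take a general $\Theta\sim_{\mathbf Q}-\epsilon H$ with small coefficients. Then $A-\epsilon H\sim_{\mathbf Q}K_{\tilde Z}+\Theta+E$. For large $c$ we also have $-cH\sim_{\mathbf Q}K_{\tilde Z}+\Theta+\Theta'$, with $\Theta'$ general and ample. Finite generation of such rings is unaffected by passing to a sublattice of finite index, so this part is finitely generated too. ∎

Put $B=R[T]$ and $\bar B=\bar R[T]$. From now on, *degree* and *homogeneous* refer to the variable $T$. Let $w_0$ be the trivial valuation on $\bar B$. For $1\le i\le h$, define a valuation by
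$$w_i(aT^m)=\frac{\operatorname{ord}_{E_i}(a)-mH_i}{A_i}.$$
The *weight* of a homogeneous element is $w=\min(w_0,\dots,w_h)$. Let $\bar B_{\ge\gamma}$ be the span of the homogeneous elements of weight at least $\gamma$. It is zero for $\gamma>0$. For $\gamma\le0$, its part of degree $m$ is
$$H^0\big(\tilde Z,\lfloor-\gamma A\rfloor-mH\big)\,T^m. \tag{2.5}$$
The associated graded ring $\bar G$ embeds in the product of the graded rings of the $w_i$. It is therefore reduced.

By Lemma 2.2 there are homogeneous elements $\bar b_1=T,\bar b_2,\dots,\bar b_r$, of positive degrees and weights $\gamma_i\le0$, such that each $\bar B_{\ge\gamma}$ is spanned over $\bar R$ by the monomials in the $\bar b_i$ of total weight at least $\gamma$. Give a variable $y_i$ the degree and weight of $\bar b_i$. There are finitely many monomials in the $y_i$ of each degree. Write
$$\bar G=\bar R[y_1,\dots,y_r]/(\bar\rho_1,\dots,\bar\rho_l),$$
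where $\bar\rho_j$ is homogeneous and all its monomials have the same weight $d_j$.

We wish to lift this structure to $B$ while giving $f$ as small a weight as possible. For $\theta\ge1$ and $P=\sum c_\nu y^\nu\in R[y]$, put
$$W_\theta(P)=\min_\nu\Big(\theta\operatorname{ord}_f(c_\nu)+\sum_i\nu_i\gamma_i\Big).$$
For homogeneous elements of $B$, put $(aT^m)'=a'T^m$, using the map of Lemma 2.1.

A *lifting of slope $\theta$* consists of homogeneous elements $b_1=T,b_2,\dots,b_r\in B$ reducing to the $\bar b_i$, and homogeneous polynomials $\rho_j,P_i\in R[y]$ of the same degrees as $\bar\rho_j$ and $y_i$, satisfying two conditions.

**(i)** $\rho_j(b)=0$ and $W_\theta(\rho_j)\ge d_j$, and the weight $d_j$ part of $\rho_j \bmod f$ is $\bar\rho_j$.

**(ii)** $P_i(b)=b_i'$ and $W_\theta(P_i)\ge\gamma_i-\theta$.

Given a lifting, let $B_{\ge\gamma}=\{P(b):W_\theta(P)\ge\gamma\}$. Let $w_\theta$ be the corresponding weight on homogeneous elements, $G$ the associated graded ring, and $u\in G$ the class of $f$ in weight $\theta$. Since $b_1=T$ and all $\gamma_i\le0$, we have
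$$w_\theta(aT^m)\ge m\gamma_1,\qquad B_{\ge\gamma}\subset f^{\lceil\gamma/\theta\rceil}B\quad(\gamma\ge0). \tag{2.6}$$

**Lemma 2.3.** *For every lifting of slope $\theta$ and every $\gamma$, the sequence*
$$0\to B_{\ge\gamma-\theta}\xrightarrow{\ f\ }B_{\ge\gamma}\to\bar B_{\ge\gamma}\to0$$
*is exact. The element $u$ is not a zero divisor in $G$, we have $G/uG=\bar G$, and $G$ is reduced.*

**Proof.** Only exactness in the middle needs proof. Suppose $P$ is homogeneous, $W_\theta(P)\ge\gamma$, and $P(b)\in fB$. The reduction $\bar P\in\bar R[y]$ vanishes at $\bar b$. So its part of lowest weight, say of weight $\delta\ge\gamma$, vanishes in $\bar G$. That part is therefore $\sum\bar c_j\bar\rho_j$, with $\bar c_j$ of weight $\delta-d_j$.

Lift the $\bar c_j$ monomial by monomial, and subtract $\sum c_j\rho_j$ from $P$. By (i), this preserves both $P(b)$ and the inequality $W_\theta(P)\ge\gamma$, and it raises the lowest weight of $\bar P$. After finitely many steps $P=fQ$ with $W_\theta(Q)\ge\gamma-\theta$, as required.

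Passing to graded pieces gives the assertions about $u$. By (2.6), a nonzero element of $G$ of a single degree and weight can be written $u^eg$ with $g\notin uG$. If it were nilpotent, the image of $g$ would be a nonzero nilpotent of $\bar G$. Hence $G$ is reduced. ∎

**Lemma 2.4.** *For a lifting of rational slope $\theta$, there is a finite set $\mathcal V$ of divisorial valuations of $L$, nonnegative on $R$, such that $w_\theta(b)=\min_{V\in\mathcal V}V(b)$ for all homogeneous $b\in B$, and*
$$V(\Omega)\le V(f)+1\qquad(V\in\mathcal V). \tag{2.7}$$

**Proof.** Let $N$ be a common multiple of the $A_i$ and the denominator of $\theta$. The Rees algebra
$$\mathcal R=\bigoplus_{j\in\mathbf Z}B_{\ge j/N}\,t^{-j}$$
is a domain, generated over $R$ by $t$, the element $u=ft^{-N\theta}$, and the $b_it^{-N\gamma_i}$. We have $\mathcal R[1/t]=R[T,t^{\pm1}]$ and $\mathcal R/t\mathcal R=G$. By Lemma 2.3, $\mathcal R/u\mathcal R$ is the Rees algebra $\bar{\mathcal R}$ of $\bar B$, and $\mathcal R/(t,u)=\bar G$.

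As $G$ is reduced, $\mathcal R$ localized at a minimal prime $\mathfrak p$ of $(t)$ is a discrete valuation ring with uniformizer $t$. Let $V$ be its valuation, scaled so that $V(t)=1/N$, and let $\mathcal V$ be the set of these valuations. If $w_\theta(b)=j/N$, then $bt^{-j}$ has nonzero image in $G$, so it lies outside some $\mathfrak p$. This proves the formula for $w_\theta$.

Fix $\mathfrak p$. Since $u$ is not a zero divisor in $G$, we have $u\notin\mathfrak p$, and so $V(f)=\theta$. Also $u$ is not a unit modulo $\mathfrak p$. Its inverse would have degree 0 and weight $-\theta$, which (2.6) forbids. Let $\mathfrak q$ be a minimal prime over $\mathfrak p+(u)$. It has height 2, so it is minimal over $(t,u)$. Since $\bar G$ is reduced, $\mathcal O=\mathcal R_{\mathfrak q}$ is regular, with parameters $t$ and $u$.

The minimal prime of $\bar G$ given by $\mathfrak q$ is the kernel of the map to the graded ring of some $w_i$, where $0\le i\le h$. Extend $w_i$ monomially to a valuation $V_i$ with $V_i(t)=1/N$. It is nonnegative on $\bar{\mathcal R}$ and has center $\mathfrak q$, so it is the valuation of $\mathcal O/u\mathcal O$. By the definitions of $A_i$ and $w_i$,
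$$V_i\Big(\omega_Z\wedge\frac{dT}{T}\wedge\frac{dt}{t}\Big)=\begin{cases}0,&i=0,\\ 1,&i\ge1.\end{cases} \tag{2.8}$$

For large $m$ the divisor $-mH$ is globally generated, so there is an element $aT^m\in\bar B_{\ge0}$ with $w_i(aT^m)=0$. A homogeneous lift of it to $B_{\ge0}$ is a unit of $\mathcal O$ that vanishes on $\{T=0\}$. Thus the closure of the divisor $\{T=0\}\subset\operatorname{Spec}\mathcal R[1/t]$ does not pass through $\mathfrak q$. It follows that on $\operatorname{Spec}\mathcal O$ the divisor of $\Omega$ is supported on $t=0$. Hence
$$\Omega=t^e\,du\wedge\frac{dt}{t}\wedge\Theta,$$
where $e$ is an integer and $du\wedge dt\wedge\Theta$ generates the top forms of $\mathcal O$.

We get $V(\Omega)=e/N$. The residue of $\Omega/f$ along $u=0$ is, up to sign, the form in (2.8), and its $V_i$-value is $e/N-\theta$. Therefore $V(\Omega)\le\theta+1$. ∎

The next lemma is the main step.

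**Lemma 2.5.** *There is a lifting of slope 1.*

**Proof.** We first check that liftings exist for large $\theta$. Choose any homogeneous lifts $b_i$, with $b_1=T$. Each $\bar\rho_j$ is the lowest weight part of a homogeneous relation among the $\bar b_i$. Lift that relation to $R[y]$ monomial by monomial. Its value at $b$ has the form $faT^m$, and subtracting $fay_1^m$ gives $\rho_j$. If $b_i'=aT^m$, take $P_i=ay_1^m$. The inequalities in (i) and (ii) then hold for large $\theta$.

For fixed $b_i,\rho_j,P_i$, each of these inequalities has the form $e\theta\ge c$. Here $e$ is a nonnegative integer, and $c$ belongs to a finite set of rationals that does not depend on the choices. So the least admissible $\theta\ge1$ belongs to a fixed finite set of rationals. Consequently there is a smallest $\theta\ge1$ for which a lifting exists.

Suppose this $\theta$ exceeds 1, and fix a lifting of slope $\theta$. Lemmas 2.1 and 2.4 give
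$$w_\theta\big((b+c)'-b'-c'\big)\ge\min(w_\theta(b),w_\theta(c))-1, \tag{2.9a}$$
$$w_\theta\big((bc)'-b'c-bc'\big)\ge w_\theta(b)+w_\theta(c)-1. \tag{2.9b}$$
Here $b$ and $c$ are homogeneous, and of the same degree in (2.9a).

We claim that if $b\in B_{\ge\gamma}$ is homogeneous, then $b'\in B_{\ge\gamma-\theta}$. This holds for elements of $R$ with $\gamma=0$, and for $f$ with $\gamma=\theta$, because $R\subset B_{\ge0}$. It holds for $b_i$ with $\gamma=\gamma_i$ by (ii). By (2.9) it passes to products and sums, which proves the claim.

Since $\theta>1$, the errors in (2.9) vanish on passing to $G$. So $b\mapsto b'$ induces a derivation $\partial$ of $G$ that preserves degree and lowers weight by $\theta$. As $f'\equiv1 \bmod f$, we have $\partial u=1$. By (2.6), $\partial$ is locally nilpotent, and it kills $\bar R$ and the class of $T$.

We now use the classical projection attached to such a derivation,
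$$\Pi(g)=\sum_{e\ge0}\frac{(-u)^e}{e!}\,\partial^eg .$$
It is an $\bar R$-algebra homomorphism from $G$ onto $\ker\partial$, with kernel $uG$, and it preserves degree and weight. Moreover $\Pi(g)\equiv g \bmod u$ and $G=(\ker\partial)[u]$.

Choose homogeneous elements $\hat b_i\in B_{\ge\gamma_i}$, with $\hat b_1=T$ and $\hat b_i\equiv b_i \bmod f$, whose classes are the images under $\Pi$ of the classes of the $b_i$. These classes and $u$ generate $G$ over $\bar R$.

Every homogeneous $b\in B_{\ge\gamma}$ can be written as $Q(\hat b)$ with $W_\theta(Q)\ge\gamma$. To see this, repeatedly subtract such expressions to raise the weight of $b$. By (2.6) we eventually reach a remainder $f^eaT^m$ with $e$ as large as we like. This remainder is the value of $f^eay_1^m$.

Let $\hat\rho_j$ be a lift of $\bar\rho_j$ to $R[y]$, monomial by monomial. The classes of the $\hat b_i$ lie in $\ker\partial\cong\bar G$, so they satisfy the relations $\bar\rho_j$. Hence
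$$\hat\rho_j(\hat b)=Q_j(\hat b)\quad\text{with}\quad W_\theta(Q_j)>d_j .$$
Since $\partial$ kills the class of $\hat b_i$, we also have
$$\hat b_i'=\hat P_i(\hat b)\quad\text{with}\quad W_\theta(\hat P_i)>\gamma_i-\theta .$$
These finitely many strict inequalities persist when $\theta$ is decreased slightly. The elements $\hat b_i$, $\hat\rho_j-Q_j$ and $\hat P_i$ then form a lifting of smaller slope, a contradiction. ∎

## 3. Proofs of Theorems 1.1, 1.2, 1.3, and 1.4.

**Proof of Theorem 1.1.** Since $Z$ is normal, its irreducible components are disjoint. The resolution is to be an isomorphism off $Z$, so we may treat one component at a time, deleting the others from $X$, and then glue. A smooth component needs no modification. We may therefore assume that we are in the setting of Section 2.

Fix a lifting of slope 1, and let $J(m,\gamma)$ be the ideal of all $a\in R$ with $aT^m\in B_{\ge\gamma}$. Each of these ideals contains a power of $f$. For $\gamma\le0$, Lemma 2.3 and (2.5) give exact sequences
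$$0\to J(m,\gamma-1)\xrightarrow{\ f\ }J(m,\gamma)\to H^0\big(\tilde Z,\lfloor-\gamma A\rfloor-mH\big)\to0. \tag{3.1}$$
Since $G$ is reduced, for every positive integer $l$ we have
$$a^l\in J(lm,l\gamma)\ \Longrightarrow\ a\in J(m,\gamma). \tag{3.2}$$

Choose $m_0$ so that $A-m_0H$ is ample, and put
$$S=\bigoplus_{l\ge0}J(lm_0,-l),\qquad Y'=\operatorname{Proj}S .$$
The algebra $S$ is the part of the finitely generated bigraded algebra $\mathcal R$ lying on one ray, so it is finitely generated. Thus $Y'\to X$ is projective, and it is an isomorphism off $Z$. By (3.1), $S$ maps onto the section ring of $A-m_0H$. This embeds $\tilde Z$ in $Y'$ as the strict transform $Z'$ of $Z$.

We claim that near $Z'$ the variety $Y'$ is smooth, the divisor of $f$ has simple normal crossings, and each of its components other than $Z'$ has $\nu=2N$.

Let $z\in Z'$, let $\mathcal O=\mathcal O_{Y',z}$, and choose $g\in S_l$ with $l\ge1$ that does not vanish at $z$. For rational $\delta$, let $M_\delta\subset k(X)$ be the localization at $z$ of
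$$\bigcup_j g^{-j}J(jlm_0,-jl-\delta).$$
These modules increase with $\delta$, and they satisfy $M_0=\mathcal O$ and $M_\delta M_{\delta'}\subset M_{\delta+\delta'}$. By (3.1) and ampleness, restriction to $Z'$ gives
$$M_\delta/fM_{\delta+1}=\mathcal O_{\tilde Z,z}(\lfloor\delta A\rfloor). \tag{3.3}$$

Choose $e\in M_{-1}$ and $e^*\in M_1$ restricting to generators of $\mathcal O_{\tilde Z,z}(-A)$ and $\mathcal O_{\tilde Z,z}(A)$. Then $ee^*$ is a unit of $\mathcal O$, so $M_{\delta+1}=e^{-1}M_\delta$ for every $\delta$. Put $v=f/e\in\mathcal O$. By (3.3), $\mathcal O/v\mathcal O=\mathcal O_{\tilde Z,z}$. Hence $\mathcal O$ is regular, and $\operatorname{div}f=Z'+D$ with $D=\operatorname{div}e$.

Let $\phi\in\mathcal O[1/e]$, and let $j$ be a positive integer with $j\delta\in\mathbf Z$. Clearing denominators in (3.2) shows that $\phi\in M_\delta$ if and only if $\phi^j\in M_{j\delta}=e^{-j\delta}\mathcal O$. Hence $M_\delta=\mathcal O(\lfloor\delta D\rfloor)$, and (3.3) yields
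$$\lfloor\delta D\rfloor\big|_{Z'}=\lfloor\delta A\rfloor\qquad\text{for every rational }\delta. \tag{3.4}$$

Near $z$, group components by multiplicity, writing $D=\sum_a aD^{(a)}$ and $A=\sum_a aE^{(a)}$ with $D^{(a)}$ and $E^{(a)}$ reduced. Then $D^{(a)}|_{Z'}=E^{(a)}$ for every $a$. Otherwise, take the largest $a$ for which this fails and put $\delta=1/a$ in (3.4). By (2.4), each $E^{(a)}$ has at most one component through $z$. So $v$ and the equations of the $D^{(a)}$ through $z$ are part of a regular system of parameters. This proves the normal crossing assertion.

Near $z$ the divisor of $\omega$ is supported on $D$. Let $\nu-1$ be its order along $D^{(a)}$. The residue of $\omega/f$ on $Z'$ is $\omega_Z$, which has order $a-1$ along $E^{(a)}$. Thus $\nu-1-a=a-1$, that is, $\nu=2a$. This proves the claim.

Now choose $Y\to Y'$ so that $Y\to X$ is a log resolution and $Y\to Y'$ is an isomorphism near $Z'$. This is possible because a resolution need not alter the locus that is already smooth with simple normal crossings [K, Theorem 10.45]. It remains to prove (1.3) for the exceptional divisors that do not meet $Z'$.

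Suppose one of them has $\nu_i<2N_i$. Choose a rational $c$ with $\max(1,\nu_i/N_i)<c<2$, and put
$$\Delta=c\operatorname{div}f-K_{Y/X}.$$
Then $K_Y+\Delta$ is $\mathbf Q$-linearly trivial, and the pushforward of $\Delta$ to $X$ is effective. The Kollár–Shokurov connectedness theorem [KM, Theorem 5.48], applied over $\mathbf C$, says that the union of the components of $\Delta$ with coefficient at least 1 is connected near every fiber of $Y\to X$.

That union consists of $Z'$ and the exceptional divisors with $\nu_j\le cN_j$. By the claim, none of the latter meets $Z'$. But a fiber meeting $D_i$ lies over a point of $Z$, so it also meets $Z'$. This contradiction proves Theorem 1.1. ∎

**Proof of Theorem 1.2.** By a partition of unity, it suffices to treat $\Phi$ supported near a single point $x_0$. If $x_0$ is not critical, then $I(\lambda)=0$ for large $|\lambda|$, and the poles of $\mathcal Z(s,\chi)$ have real part $-1$. If $f(x_0)\neq0$, then $\mathcal Z(s,\chi)$ is entire, and subtracting $f(x_0)$ does not change $|I(\lambda)|$. We may therefore assume that $x_0$ is critical, that $f(x_0)=0$, and that all critical points in the neighborhood considered lie on $f=0$.

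We use an elementary fact. If $\mathcal B\subset K$ is a ball and $N\ge1$, there is a constant $C$ such that
$$\int_{\{y\in\mathcal B:\,|y|=r\}}\psi(\mu y^N)\,dy=0\qquad\text{whenever } |\mu|r^N>C. \tag{3.5}$$
Indeed, on small balls of radius proportional to $r$, the map $y\mapsto y^N$ is a bijection onto a ball with Jacobian of constant absolute value.

Suppose first that $\tilde\alpha_{x_0}(f)\ge2$. By semicontinuity, Theorem 1.1 applies with $k=K$ on a Zariski neighborhood of $x_0$. Pull the integral back to $Y(K)$. Neighborhoods of points where $f\ne0$ contribute nothing for large $|\lambda|$. Near any other point there are analytic coordinates in which
$$f=c\,y_1^{N_1}\cdots y_e^{N_e},$$
and the absolute value of the Jacobian is a constant times $\prod|y_i|^{\nu_i-1}$. The unit factor of $f$ has been absorbed into $y_1$. If the point lies on $Z'$, we take $y_1=0$ to be $Z'$. The pullback of $\Phi$ is a finite linear combination of characteristic functions of boxes in such charts.

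Integrate first in $y_1$. If $y_1=0$ is $Z'$, then $N_1=\nu_1=1$. The phase is linear in $y_1$, and the integral vanishes unless $|\lambda y_2^{N_2}\cdots y_e^{N_e}|\le C$. Otherwise (3.5) restricts the integral to $|\lambda f|\le C$. In both cases we are left with a region
$$\prod|y_i|^{N_i}\le C/|\lambda|,$$
where the product runs over the exceptional divisors in the chart.

Let $q$ be the size of the residue field. There are $O((j+1)^{n-1})$ choices of the $|y_i|$ for which this product equals $q^{-j}$. By (1.3), each choice contributes $O(q^{-2j})$. Summing over $j$ gives
$$|I(\lambda)|\le C|\lambda|^{-2}(\log|\lambda|)^{n-1}. \tag{3.6}$$

Suppose next that $\beta=\tilde\alpha_{x_0}(f)<2$. Write $2-\beta=a/b$ with integers $a\ge1$ and $b\ge2$. For $c\in K^\times$, put
$$F_c(x,y)=f(x)+c\,(y_1^b+\dots+y_a^b).$$
By Saito's Thom–Sebastiani theorem [S2, Theorem 0.8], the minimal exponent of $F_c$ at $(x_0,0)$ is $\beta+a/b=2$. Let $c$ run through a finite set of representatives of $K^\times/K^{\times b}$. Choose a small ball $\mathcal B$ around $0$, and put $g(\mu)=\int_{\mathcal B}\psi(\mu y^b)\,dy$. For $\Phi$ supported close enough to $x_0$, (3.6) applied to $F_c$ gives
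$$|I(\lambda)|\,|g(c\lambda)|^a\le C|\lambda|^{-2}(\log|\lambda|)^{n+a-1}. \tag{3.7}$$

By (3.5) and scaling, for large $|\mu|$ the quantity $|\mu|^{1/b}g(\mu)$ depends only on the class of $\mu$ in $K^\times/K^{\times b}$. It is nonzero for some class. Otherwise $g$ would have compact support, and Fourier inversion would show that $\{y\in\mathcal B:|y^b|\le\epsilon\}$ has measure $O(\epsilon)$, which is false for $b\ge2$. Given $\lambda$, choose $c$ so that $c\lambda$ lies in that class. Then (3.7) gives
$$|I(\lambda)|\le C|\lambda|^{-\beta}(\log|\lambda|)^{n+a-1}. \tag{3.8}$$

Finally we use Igusa's expansion ([I], or [D, Corollary 1.4.5]). For large $|\lambda|$, $I(\lambda)$ is a finite linear combination of functions
$$\chi(\operatorname{ac}\lambda)\,|\lambda|^{z}(\log|\lambda|)^j,\qquad 0\le j\le n-1.$$
Every pole $z$ of a zeta function (1.2) occurs in it with a nonzero coefficient, apart from a simple pole at $q^{-s}=q$ for the trivial character. The estimates (3.6) and (3.8) exclude all terms with $\operatorname{Re}z>-\alpha$. This proves both a) and b). ∎

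**Proof of Theorems 1.3 and 1.4.** Take $K=\mathbf Q_p$, the standard character $\psi$, and the characteristic function $\Phi$ of $\mathbf Z_p^n$. The normalized sum in Theorem 1.4 is then $I(a/p^m)$, so part a) follows from Theorem 1.2. Part b) follows from the inequality $\tilde\alpha_x(f)\ge(n-s)/d$, which is deduced from [MP2] in [CN, Section 2].

For Theorem 1.3, orthogonality of characters gives
$$p^{-m(n-1)}\,\#\{x \bmod p^m:f(x)\equiv c\}=\sum_{j=0}^m\ \sum_{a\in(\mathbf Z/p^j\mathbf Z)^\times}I(a/p^j)\,e^{-2\pi iac/p^j}.$$
By Theorem 1.4, for $j\ge1$ the $j$th term is $O(j^{n-1}p^{-j(\alpha(f)-1)})$, uniformly in $c$. Since $\alpha(f)>1$, the infinite series converges. Let $\delta_p(c)$ be its sum. The terms with $j>m$ give the stated error. ∎
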